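# Edgeworth Expansions of Every Order for High-Dimensional Rectangles under Arbitrary Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Edgeworth expansion of a normalized sum of $n$ i.i.d. vectors in $\mathbb R^p$ is valid to every order, uniformly over rectangles, with a remainder that depends on $p$ only through a power of $\log p$. We assume sub-exponential tails and Cramér's condition for the standardized one-dimensional projections. The covariance matrix is arbitrary and may be singular. It follows that the Gaussian approximation of the sup-norm has error $1/n$ up to logarithms. We also obtain expansions of every order for Efron's bootstrap. The main tool is an anti-concentration inequality for a Gaussian vector conditioned on a polytope of small probability.

**Keywords.** Anti-concentration, Edgeworth expansion, Cramér's condition, bootstrap, singular covariance.

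## 1 Introduction

Edgeworth expansions are the standard means of going beyond the central limit theorem, and the higher-order theory of the bootstrap rests on them [5, 15]. Let $X,X_1,\dots,X_n$ be i.i.d. centered vectors in $\mathbb R^p$ with covariance $\Sigma$. Put $S_n=n^{-1/2}\sum_iX_i$ and let $Z\sim N(0,\Sigma)$. Write $\chi_j(u)$ for the $j$th cumulant of $u\cdot X$, and define polynomials $\pi_k$ by the formal identity
$$\exp\Big(\sum_{j\ge1}\frac{t^j\chi_{j+2}(u)}{(j+2)!}\Big)=\sum_{k\ge0}t^k\pi_k(u).$$
The expansion of order $r$ is the signed measure $\Psi_r$ given by
$$\Psi_r(f)=\sum_{k=0}^rn^{-k/2}\,\pi_k(\nabla_y)\,\mathbb Ef(Z+y)\Big|_{y=0}.$$
Only derivatives along the range of $\Sigma$ occur, so this makes sense for singular $\Sigma$. For fixed $p$, moment assumptions and Cramér's condition give
$$\sup_R|\mathbb P(S_n\in R)-\Psi_r(R)|=O(n^{-(r+1)/2}),\tag{1.1}$$
where $R$ ranges over rectangles [5].

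For $r=0$, the theory begun in [6] now gives (1.1) with only logarithmic dependence on $p$ and no restriction on correlations [8, 18]. We study whether the same holds for every $r$. To our knowledge, this has been open under Cramér's condition even for $r=1$ and well-conditioned $\Sigma$. The classical proof integrates characteristic functions over $\mathbb R^p$, which is of no use when $p\gg n$.

Our main tool is related to the work of Belloni, Fang and Shen [2] on the difference of two Gaussian maxima. They write the density of a tie as a sum over the maximizing coordinates and integrate by parts. The whole sum then costs only an expected Gaussian maximum, and no eigenvalue of $\Sigma$ enters. We also use integration by parts and a Gaussian maximum, for a Gaussian vector conditioned on a polytope. The resulting bound is relative to the probability of the polytope, so it can be iterated.

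### 1.1 Major contributions

Our main result, Theorem 3.1, answers the question affirmatively. For fixed $r$ and fixed tail and Cramér constants, it gives
$$\sup_R|\mathbb P(S_n\in R)-\Psi_r(R)|\lesssim\Big(\frac{\log^\nu(pn)}n\Big)^{(r+1)/2}$$
for every $\Sigma$, once the ratio in parentheses is small. Here $\nu$ is universal. The theorem covers all centered log-concave laws. When $\Sigma$ is well conditioned, $\log^\nu(pn)$ can be replaced by $\log^3p$ (Theorem 3.3). The expansion also holds for Efron's bootstrap (Theorem 3.4).

For the proof, we approximate the indicator of a rectangle by a mixture of functions that are smooth outside a subspace of polylogarithmic dimension. Fourier analysis is needed only on these subspaces.

### 1.2 Literature review

Without restrictions on correlations, the rate of Gaussian approximation over rectangles was improved to $n^{-1/4}$ in [7], to $n^{-1/3}$ in [14], and to $n^{-1/2}$ in [8, 18], all up to logarithms. The last rate was obtained earlier for log-concave summands [12], and when every triple of coordinates is nondegenerate [13].

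Anderson, Hall and Titterington [1] studied the size of Edgeworth terms in very high dimension. Zhilova [20] obtained higher-order approximations for balls and half-spaces. The closest work is Koike's [17], which validates one correction term over rectangles when $\Sigma$ is nonsingular and the summands have Stein kernels. That result allows $p$ to grow faster than ours does. Its assumptions exclude the empirical distribution, which has no Stein kernel and has singular covariance when $p\ge n$.

Several of our tools have precedents. The unconditional anti-concentration bound for polytopes is Nazarov's [19]. The quantity in (2.1) below is a normalized form of the convex influence of [9], and we estimate it with one step of Eldan's localization [10]. Splitting by the first violated constraint appears in [16], smoothing adapted to the sup-norm in [3], and expansion by finite differences in [4].

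**Paper organization.** Section 2 contains the Gaussian inequalities and Section 3 the expansions, which are proved in Section 4. Section 5 lists what remains open. The Appendix proves one auxiliary lemma.

**Notations.** $C$ denotes a universal constant that may change between occurrences. $G$ and $G'$ are independent standard Gaussian vectors with law $\gamma$. We write $|\cdot|$ for the Euclidean norm, $\|u\|_\Sigma=(u^\top\Sigma u)^{1/2}$, and $\|\xi\|_{\psi_1}=\inf\{c>0:\mathbb Ee^{|\xi|/c}\le2\}$. The derivative in direction $y$ is $\partial_y$. The orthogonal projection onto $W$ is $\Pi_W$, and $\Pi_W^\perp=I-\Pi_W$. A rectangle is a product of arbitrary intervals.

## 2 Anti-concentration inequalities

### 2.1 Anti-concentration conditional on a polytope

A *polytope* is an open set
$$P=\{x\in\mathbb R^d:s_j(x)>0\text{ for }j\le m\},\qquad s_j(x)=b_j-a_j\cdot x,\quad a_j\ne0.$$
We assume nothing about the angles between the $a_j$.

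**Theorem 2.1.** *Suppose $\gamma(P)\ge e^{-D}$, where $D\ge\max\{1,\log2m\}$. Let $Y$ have the law of $G$ given $G\in P$, and put $\sigma_j=\mathbb Es_j(Y)$. Then*
$$d-\mathbb E|Y|^2\le CD^3,\tag{2.1}$$
$$\mathbb P\big(\min_js_j(Y)/\sigma_j\le\delta\big)\le CD^3\delta\qquad(\delta>0).\tag{2.2}$$

The proof uses the following lemma, which is proved in the Appendix.

**Lemma 2.2.** *Suppose that $N(z,\lambda^2I)$ gives $P$ mass at least $e^{-D}$, and let $\mu$ be its conditional mean on $P$. Then:*

*(a) $|\mu-z|\le\lambda\sqrt{2D}$;*

*(b) $\lambda|a_j|\le2e^Ds_j(\mu)$ for all $j$;*

*(c) some subspace $W$ spanned by at most $D$ of the $a_j$ satisfies $\lambda|\Pi_W^\perp a_j|\le15s_j(\mu)$ for all $j$.*

*Proof of Theorem 2.1.* By projecting onto the span of the $a_j$, we may assume $d\le m$. Put $J=d-\mathbb E|Y|^2$. In proving (2.1) we may assume $J\ge0$.

*Step 1: integration by parts.* Let $\phi_z$ be the density of $N(z,\lambda^2I)$, and put $e^{-D_z}=\int_P\phi_z$. Write $\mathbb E_z$ for expectation when $Y$ has density $e^{D_z}\phi_z1_P$, and let $\mu_z=\mathbb E_zY$. Assign each facet $\mathcal F$ of $P$ to one index $j$ that defines it, and set
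$$\alpha_j(z)=e^{D_z}|a_j|^{-1}\int_{\mathcal F}\phi_z.$$
Set $\alpha_j(z)=0$ for the other indices. The divergence theorem for the field $(x-w)\phi_z(x)$ gives
$$\sum_j\alpha_j(z)s_j(w)=d-\lambda^{-2}\mathbb E_z[(Y-z)\cdot(Y-w)].\tag{2.3}$$
Taking $w=\mu_z$, and separately comparing the terms linear in $w$, we obtain
$$I(z):=\sum_j\alpha_j(z)s_j(\mu_z)=d-\frac{\mathbb E_z|Y-\mu_z|^2}{\lambda^2}\in[0,d],\qquad\sum_j\alpha_j(z)a_j=\frac{z-\mu_z}{\lambda^2}.\tag{2.4}$$

*Step 2: averaging over $z$.* Fix $\lambda=1/(242D)$. With $Y$ as in the theorem, let
$$z=(1-\lambda^2)Y+\lambda\sqrt{1-\lambda^2}\,G'.$$
Conditional expectation given $z$ is then $\mathbb E_z$, and $z$ has density $e^{-D_z}/\gamma(P)$ with respect to $N(0,(1-\lambda^2)I)$. Hence $\mathbb Ee^{D_z}\le e^D$ and $\mathbb ED_z\le D$. Moreover, $\mathbb E\alpha_j(z)$ is the corresponding weight for the standard Gaussian. Applying (2.3) to the standard Gaussian with $w=0$ gives
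$$J=\mathbb E\sum_j\alpha_j(z)b_j=\mathbb E\Big[I(z)+\sum_j\alpha_j(z)\,a_j\cdot\mu_z\Big].\tag{2.5}$$
Since $\mathbb E|Y-z|^2=\lambda^2d-\lambda^4J$, Lemma 2.2(a) yields
$$\mathbb EI(z)=\lambda^2J+\lambda^{-2}\mathbb E|\mu_z-z|^2\le\lambda^2J+2D.\tag{2.6}$$

*Step 3: a Gaussian maximum.* Let $\mathcal M(x)=\max_V|\Pi_Vx|$, where $V$ ranges over subspaces spanned by at most $6D$ of the $a_j$. There are at most $e^{6D^2}$ such subspaces. By Jensen's inequality,
$$\mathbb Ee^{\mathcal M(\mu_z)^2/4}\le\mathbb Ee^{\mathcal M(Y)^2/4}\le e^De^{6D^2}2^{3D}\le e^{10D^2}.$$
So the event $\mathcal G=\{D_z\le5D,\ \mathcal M(\mu_z)\le8D\}$ satisfies $\mathbb P(\mathcal G^c)\le2e^{-4D}$.

On $\mathcal G$, take $W$ from Lemma 2.2(c) for $N(z,\lambda^2I)$. By (2.4),
$$\sum_j\alpha_j(z)\,a_j\cdot\Pi_W\mu_z\le\lambda^{-1}\sqrt{10D}\cdot8D\le26D^2/\lambda.$$
The vector $\Pi_W^\perp a_j$ lies in the span of $W$ and $a_j$. Therefore
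$$\sum_j\alpha_j(z)\,\Pi_W^\perp a_j\cdot\mu_z\le8D\sum_j\alpha_j(z)|\Pi_W^\perp a_j|\le120D\,I(z)/\lambda.$$

On $\mathcal G^c$, the bracket in (2.5) is at most $d+\lambda^{-1}\sqrt{2D_z}\,|\mu_z|$. We have $\mathbb E|\mu_z|^2\le d\le e^D/2$. The bound $D_z\le5D+e^{D_z-5D}$ gives $\mathbb E[D_z1_{\mathcal G^c}]\le11De^{-4D}$. By Cauchy–Schwarz, $\mathcal G^c$ contributes at most $2/\lambda$ to (2.5).

Together with (2.6), these estimates give
$$J\le\frac{121D}\lambda(\lambda^2J+2D)+\frac{28D^2}\lambda=\frac J2+\frac{270D^2}\lambda.$$
This proves (2.1).

*Step 4: the boundary layer.* Let $\mu=\mathbb EY$. For $\delta<1$, the set $P_\delta=\{\min_js_j/\sigma_j>\delta\}$ equals $\mu+(1-\delta)(P-\mu)$. Let $Y_\delta$ have the law of $G$ given $G\in P_\delta$. A change of variables shows that
$$-\frac d{d\delta}\log\gamma(P_\delta)=\frac{d-\mathbb E|Y_\delta|^2+\mu\cdot\mathbb EY_\delta}{1-\delta}.$$
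As long as $\delta\le1/2$ and $\gamma(P_\delta)\ge\gamma(P)/e$, the right side is at most $CD^3$, by (2.1) and Lemma 2.2(a). Hence $\gamma(P_\delta)\ge e^{-CD^3\delta}\gamma(P)$ for $\delta\le1/(CD^3)$. This proves (2.2), which is trivial for larger $\delta$. ∎

**Remark 1.** Dividing an unconditional bound by $\gamma(P)$ would cost a factor $e^D$. Theorem 2.1 costs only $D^3$ because it measures each gap $s_j$ in units of its conditional mean.

### 2.2 Iterating the inequality

Let $\Lambda$ be an integer larger than a suitable universal constant, and set
$$D=\Lambda^5,\qquad\beta=\Lambda^{18},\qquad\eta=2^{1-\Lambda^3},\qquad\psi(x)=\exp(-\Lambda^6e^{-\beta x}).$$
Fix a list $a_1,\dots,a_m$ that is closed under negation, with $2m\le e^\Lambda$. Let $\mathcal P$ be the class of polytopes whose normals form a sublist. Call $P\in\mathcal P$ a *cell* if $\gamma(P)\ge e^{-D}$. For a cell, with $\sigma_j$ as in Theorem 2.1, define
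$$F_P(x)=\prod_j\psi\big(s_j(x)/\sigma_j\big).$$

**Proposition 2.3.** *For each $K\in\mathcal P$ there is a random family $\mathcal C$ of at most $e^{\Lambda^4}$ cells such that $f_K=\mathbb E\sum_{P\in\mathcal C}F_P$ satisfies*
$$0\le f_K\le1_K+\eta,\qquad\int f_K\,d\gamma\ge\gamma(K)-\eta,\qquad\mathbb E\sum_{P\in\mathcal C}\gamma(P)\le2\gamma(K).$$

*Proof.* To split a cell $P$, draw independent variables with distribution function $\psi$, and let $\tau_j$ be their positive parts. The *core* of $P$ is $\{s_j>\tau_j\sigma_j\text{ for all }j\}$. Its $j$th *child* is
$$\{x\in P:\ s_i(x)>\tau_i\sigma_i\text{ for }i<j,\ \ s_j(x)<\tau_j\sigma_j\}.$$
The children belong to $\mathcal P$. The core and the children are disjoint and cover $P$ up to a null set.

A point $x$ lies in the core with probability $F_P(x)1_P(x)$. By (2.2), the set $\{\min_js_j/\sigma_j>\Lambda^{-16}\}$ carries at least three quarters of $\gamma(P)$. On this set, $F_P\ge\exp(-m\Lambda^6e^{-\Lambda^2})\ge3/4$. The children therefore have expected total mass at most $\gamma(P)/2$.

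Start from $K$, and recursively split every node that is a cell and has depth less than $\Lambda^3$. Let $\mathcal C$ consist of the nodes that are split. The tree has at most $(m+1)^{\Lambda^3}\le e^{\Lambda^4}$ nodes. Those at depth $i$ have expected total mass at most $2^{-i}\gamma(K)$, which gives the third assertion.

The cores are disjoint subsets of $K$, and $F_P\le e^{-\Lambda^6}$ outside $P$. This gives the first assertion. The unsplit nodes have expected total mass at most $2^{-\Lambda^3}+e^{\Lambda^4-D}\le\eta$, which gives the second. ∎

## 3 Application: Edgeworth expansions in high dimensions

**Condition 3.1.** There are $B\ge1$ and $\kappa\in(0,1]$ such that, for all $u\in\mathbb R^p$:

(A) $\|u\cdot X\|_{\psi_1}\le B\|u\|_\Sigma$;

(B) $|\mathbb Ee^{\mathrm iu\cdot X}|\le1-\kappa$ whenever $\|u\|_\Sigma\ge1$.

For an integer $r\ge0$, put $L=r+B+\kappa^{-1}+\log(pn)$.

**Theorem 3.1.** *There are universal constants $C_0$ and $\nu$ with the following property. Suppose that Condition 3.1 holds and that $\varepsilon_n:=(C_0L)^\nu/n\le1$. Then every rectangle $R$ satisfies*
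$$|\mathbb P(S_n\in R)-\Psi_r(R)|\le\varepsilon_n^{(r+1)/2}\Big(\mathbb P(Z\in R)+\frac1{pn}\Big).$$

**Remark 2.** Condition 3.1 is preserved by linear maps. The theorem therefore covers all polytopes with $p$ facets, in any ambient dimension. Centered log-concave laws satisfy the condition with universal constants. Part (A) is Borell's inequality. For part (B), the symmetrization $\xi$ of a standardized projection has variance $2$ and density at most $1$, so $\mathbb E(1-\cos t\xi)$ is bounded below for $|t|\ge1$.

**Corollary 3.2.** *Under the assumptions of Theorem 3.1 with $r=1$,*
$$\sup_x\big|\mathbb P(\|S_n\|_\infty\le x)-\mathbb P(\|Z\|_\infty\le x)\big|\le2(C_0L)^\nu/n.$$
*If all third moments of $X$ vanish, the same bound holds over all rectangles.*

*Proof.* The polynomial $\pi_1=\chi_3/6$ is homogeneous of degree three. If $R=-R$, then $y\mapsto\mathbb P(Z+y\in R)$ is even. So $\Psi_1(R)=\mathbb P(Z\in R)$ in both cases. ∎

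For well-conditioned $\Sigma$, coordinatewise tail bounds suffice and the logarithmic factor improves.

**Theorem 3.3.** *Suppose that $p\ge3$, $\Sigma\succeq\sigma^2I$, every coordinate of $X$ has $\psi_1$-norm at most $B$, and Condition 3.1(B) holds. If $\log p\le n^{1/(3\nu)}$, then*
$$\sup_R|\mathbb P(S_n\in R)-\Psi_r(R)|\le C(r,B/\sigma,\kappa)\Big(\frac{\log^3p}n\Big)^{(r+1)/2}.$$

Finally, let $S_n^*$ be the normalized sum of $n$ independent draws from the centered sample $X_1-\bar X,\dots,X_n-\bar X$. Let $\hat\Psi_r$ be the expansion computed from this empirical law.

**Theorem 3.4.** *Under the assumptions of Theorem 3.1, with probability at least $1-1/(pn)$,*
$$\sup_R\big|\mathbb P(S_n^*\in R\mid X_1,\dots,X_n)-\hat\Psi_r(R)\big|\le2\varepsilon_n^{(r+1)/2}.$$

## 4 Proofs of main theoretical results

All three theorems follow from the next proposition, with $\nu=700$. We have not tried to reduce the exponents. Throughout, $\Lambda_0$ is a sufficiently large universal constant, so that a constant factor can be absorbed into one power of $\Lambda$.

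**Proposition 4.1.** *Let $\Lambda\ge\max\{\Lambda_0,2r,\log(4pn)\}$ be an integer with $n\ge\Lambda^{700}$. Call $u$ sparse if it has at most $\Lambda^6$ nonzero entries. Assume:*

*(i) $\|u\cdot X\|_{\psi_1}\le e^\Lambda\|u\|_\Sigma$ for all $u$;*

*(ii) $\|u\cdot X\|_{\psi_1}\le\Lambda^{12}\|u\|_\Sigma$ for sparse $u$;*

*(iii) $|\mathbb Ee^{\mathrm iu\cdot X}|\le1-1/\Lambda$ for sparse $u$ with $1\le\|u\|_\Sigma\le e^{\Lambda^9}$.*

*Then every rectangle $R$ satisfies*
$$|\mathbb P(S_n\in R)-\Psi_r(R)|\le(\Lambda^{700}/n)^{(r+1)/2}\big(\mathbb P(Z\in R)+e^{-\Lambda}\big).$$

### 4.1 The expansion for one cell

Delete coordinates of zero variance. Write $X=\Gamma\tilde X$, where $\tilde X$ has identity covariance on $\mathbb R^d$ and $d=\operatorname{rank}\Sigma$. In Sections 4.1 and 4.2 we work with $\tilde X$ and drop the tilde. Rectangles become polytopes, up to their boundaries, whose normals $a_j$ are the rows of $\Gamma$ and their negatives. Sparse vectors become combinations of at most $\Lambda^6$ normals, and $\|\cdot\|_\Sigma$ becomes $|\cdot|$.

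Any characteristic function satisfies $1-|\varphi(ku)|^2\le k^2(1-|\varphi(u)|^2)$ for integers $k$. Taking $k=\lceil1/|u|\rceil$ and using (iii), we get
$$1-|\mathbb Ee^{\mathrm iu\cdot X}|\ge\frac{\min\{|u|^2,1\}}{8\Lambda}\qquad\text{for sparse }u\text{ with }|u|\le e^{\Lambda^9}.\tag{4.1}$$
The same bound holds for $G$.

Fix a cell $P$ and write $F=F_P$. Take $W$ from Lemma 2.2(c) for $N(0,I)$, and write $\Pi=\Pi_W$. Set $\bar a_j=\Pi^\perp a_j/\sigma_j$, so that $|\bar a_j|\le15$. For real or complex $y$, define
$$\|y\|_*=\max\{|\Pi y|,\ \max_j|\bar a_j\cdot y|\}.$$

All the $\bar a_j$ and all vectors in $W$ are sparse. Let $V$ be a sum of $i$ independent vectors, each distributed as $X$ or $G$. By (ii) and Bernstein's inequality, $\|u\cdot V\|_{\psi_1}\le C\Lambda^{12}\sqrt i\,|u|$ for sparse $u$. Summing over a basis of $W$ and applying the maximal inequality over $j$ gives
$$(\mathbb E\|V\|_*^q)^{1/q}\le\beta q\sqrt i\qquad(q\ge1).\tag{4.2}$$

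For real $x$, there are positive numbers $c_j(x)$ such that
$$F(x+\Pi^\perp y)=\exp\Big(-\sum_jc_j(x)e^{\beta\bar a_j\cdot y}\Big).\tag{4.3}$$
This is holomorphic in $y$, and its modulus is at most $1$ when $\|y\|_*\le1/\beta$. We use Cauchy's estimate in the following form. If $h(x+\cdot)$ is holomorphic and bounded by $H$ on $\{\|y\|_*\le1/b\}$, then
$$|\partial_{y_1}\cdots\partial_{y_\ell}h(x)|\le H(\ell b)^\ell\prod_i\|y_i\|_*.\tag{4.4}$$

Put $N=\Lambda^6$, $t_n=n^{-1/2}$ and $\theta=\Lambda^{333}t_n\le1/\Lambda$. With $T_i=X_1+\dots+X_i$, define
$$U_i(t)=\mathbb EF\big(tT_i+\sqrt{1-it^2}\,G\big),\qquad\mathcal B=\sum_{k<N}\binom nk\Delta^kU_0(t_n).$$
Here $\Delta$ is the forward difference in $i$. Note that $U_n(t_n)=\mathbb EF(S_n)$.

**Claim 4.2.** $|\mathbb EF(S_n)-\mathcal B|\le e^{-2D}$.

*Proof.* Here $t=t_n$. Newton's formula gives
$$|U_n-\mathcal B|=\Big|\sum_{i=0}^{n-N}\binom{n-1-i}{N-1}\Delta^NU_i\Big|\le n^N\max_i|\Delta^NU_i|.\tag{4.5}$$
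Write $U_i=\mathbb EF(V_i)$, where $V_i=t(T_i+G_{i+1}+\dots+G_n)$ and the $G_j$ are independent copies of $G$.

*Step 1: Fourier representation on $W$.* Let $\zeta=e^{-2\Lambda^8}$ and $\rho=\Lambda^{27}$, and define
$$F^\sharp(x)=\mathbb E\big[F(x+\zeta\Pi G')\,1\{|\Pi x+\zeta\Pi G'|\le\rho\}\big].$$
Since $\psi'\le\beta$, Lemma 2.2(b) shows that $F$ has Lipschitz constant at most $2m\beta e^D\le e^{2D}$. Combining this with (4.2) for $q=\Lambda^8$, we get
$$|U_i-\mathbb EF^\sharp(V_i)|\le3e^{-\Lambda^8}.$$

Let $g_w(x)=F(w+\Pi^\perp x)$ and $H_{\omega,w}(x)=e^{\mathrm i\omega\cdot x}g_w(x)$. Fourier inversion of the density of $\zeta\Pi G'$ gives
$$F^\sharp(x)=(2\pi)^{-\dim W}\int_{w\in W,\,|w|\le\rho}\int_We^{-\mathrm i\omega\cdot w-\zeta^2|\omega|^2/2}\,H_{\omega,w}(x)\,d\omega\,dw.$$
The coefficients of this mixture have total absolute mass at most $(\rho/\zeta)^D\le e^{3\Lambda^{13}}$. The region $|\omega|>\zeta^{-2}$ has mass at most $e^{-\Lambda^8}$. The region $|\omega|\le\Lambda^{60}$ has mass at most $\Lambda^{87D}$.

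*Step 2: frequencies $\Lambda^{60}<|\omega|\le\zeta^{-2}$.* Let $M=\Lambda^{14}$ and $n_0=\lfloor n\Lambda^{-102}\rfloor$. Choose $n_0$ identically distributed summands of $V_i$, and write their sum as $\xi=t(\xi_1+\dots+\xi_{n_0})$. Condition on $x=V_i-\xi$, and expand $g_w(x+\xi)$ about $x$ to degree $M-1$. By (4.2)–(4.4), the expected absolute remainder is at most
$$\big(e\beta^2M\sqrt{n_0/n}\big)^M\le2^{-M}.$$

Next expand the term of degree $\ell<M$ multilinearly in $\xi_1,\dots,\xi_{n_0}$. Each resulting summand involves at most $M$ of these vectors. After we multiply by $e^{\mathrm i\omega\cdot\xi}$ and take expectations, every other vector contributes a factor $\varphi=\mathbb Ee^{\mathrm it\omega\cdot\xi_1}$. By (4.1), $1-|\varphi|\ge\Lambda^{119}/(8n)$. The Taylor polynomial therefore contributes at most
$$|\varphi|^{n_0-M}\sum_{\ell<M}(en\beta^2M)^\ell\le e^{-\Lambda^{17}/16}e^{\Lambda^{16}}\le2^{-M}.$$
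Thus $|\mathbb EH_{\omega,w}(V_i)|\le2^{1-M}$. Let $F^\flat$ be the part of $F^\sharp$ with $|\omega|\le\Lambda^{60}$. We conclude that
$$|U_i-\mathbb EF^\flat(V_i)|\le5e^{-\Lambda^8}\qquad(0\le i\le n).\tag{4.6}$$

*Step 3: low frequencies.* For $|\omega|\le\Lambda^{60}$, estimate (4.4) applies to $H_{\omega,w}$ with $H=e$ and $b=\Lambda^{60}$. Each difference $\Delta$ applies the operator
$$h\mapsto\mathbb E[h(\cdot+tX)-h(\cdot+tG)].$$
The first two moments of $X$ and $G$ agree, so this operator is a difference of third-order Taylor remainders in integral form. Applying it $N$ times gives
$$|\Delta^N\mathbb EH_{\omega,w}(V_i)|\le e(3N\Lambda^{60})^{3N}(9\beta^3t^3)^N\le(\Lambda^{253}t^3)^N.$$
By (4.6), the right side of (4.5) is at most
$$\Lambda^{87D}(\Lambda^{253}t)^N+5(2n)^Ne^{-\Lambda^8}\le e^{-2D}.\qquad∎$$

**Claim 4.3.** $|\mathcal B-\Psi_k(F)|\le C\theta^{k+1}\gamma(P)$ *for $0\le k\le\Lambda$.*

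*Proof. Step 1: relative derivative bounds.* For $v\in[1-N/n,1]$, let $\Phi_v(y)=\mathbb EF(\sqrt v\,G+y)$. By Prékopa's theorem, $c\mapsto\log\gamma(cP)$ is concave on $(0,\infty)$. Its derivative at $c=1$ is the left side of (2.1). Hence $\mathbb P(\sqrt v\,G\in P)\le2\gamma(P)$.

Shifting the Gaussian density along $W$ gives, for real $y_0$,
$$\Phi_v(y_0+y)=\mathbb E\Big[F(\sqrt v\,G+y_0+\Pi^\perp y)\exp\Big(\frac{G\cdot\Pi y}{\sqrt v}-\frac{\Pi y\cdot\Pi y}{2v}\Big)\Big].$$
This formula extends to complex $y$ with $\|y\|_*\le2\Lambda^{-19}$, where its modulus is at most $C$.

For such $y$, we have $\operatorname{Re}e^{\beta\bar a_j\cdot y}\ge1/2$. So (4.3) gives
$$|F(x+\Pi^\perp y)|\le F(x)^{1/2}\le1_P(x)+e^{-\Lambda^6/2}.$$
When $y_0=0$, Hölder's inequality with exponent $D$ therefore improves the bound to
$$|\Phi_v(y)|\le C\big(\gamma(P)^{1-1/D}+e^{-\Lambda^6/2}\big)\le C\gamma(P).$$

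Apply (4.4) at a real point $y$. Use the improved bound if $\|y\|_*\le\Lambda^{-19}$, and the bound $C\le Ce^D\gamma(P)$ otherwise. In both cases,
$$|\partial_{y_1}\cdots\partial_{y_\ell}\Phi_v(y)|\le C\gamma(P)\,e^{\Lambda^{24}\|y\|_*}(\ell\Lambda^{19})^\ell\prod_i\|y_i\|_*.\tag{4.7}$$

*Step 2: derivatives in $t$.* For $i<N$ and $0\le t\le t_n$, we have $U_i(t)=\mathbb E\Phi_{1-it^2}(tT_i)$. The heat equation reads $\partial_v\Phi_v=\frac12\mathbb E\partial_{G'}^2\Phi_v$. Each differentiation in $t$ thus applies $\partial_{T_i}$, applies $-it\,\mathbb E\partial_{G'}^2$, or lowers a power of $t$.

After $j\le3N$ differentiations there are at most $3^j$ terms. Each has a coefficient of modulus at most $(3N)^j$ and involves at most $2j$ directional derivatives. By (4.2), $\mathbb E\exp(2\Lambda^{24}t\|T_i\|_*)\le C$. Hence (4.2), (4.7) and Hölder's inequality give
$$|U_i^{(j)}(t)|\le C\gamma(P)(9N)^j(72\Lambda^{52})^{2j}\le C\gamma(P)A^j,\qquad A=\Lambda^{111}.\tag{4.8}$$
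The same estimates justify differentiation under the expectation.

*Step 3: identifying the series.* Consider the formal series $\mathcal E(t,u)=\exp(\sum_{j\ge3}t^j\chi_j(u)/j!)$. The Taylor series of $U_i$ at zero is $\mathcal E(t,\nabla)^i\Phi_1(0)$. That of $\Delta^\ell U_0$ is therefore $(\mathcal E(t,\nabla)-1)^\ell\Phi_1(0)$, which is divisible by $t^{3\ell}$.

Let $h_\ell$ be the Taylor polynomial of $\Delta^\ell U_0$ of degree $3N-1$. Then
$$\Theta(t)=\sum_{\ell<N}\binom{t^{-2}}\ell h_\ell(t)$$
is a polynomial in $t$. Since $\theta=A^3t_n$, (4.8) gives
$$|\mathcal B-\Theta(t_n)|\le C\gamma(P)\,n^N(At_n)^{3N}=C\gamma(P)\theta^N.$$
The formal binomial theorem gives
$$\sum_{\ell\ge0}\binom{t^{-2}}\ell(\mathcal E-1)^\ell=\exp(t^{-2}\log\mathcal E)=\sum_jt^j\pi_j.$$
Our two truncations affect only powers $t^j$ with $j\ge N$. So for $j<N$, the coefficient of $t^j$ in $\Theta$ is $\pi_j(\nabla)\Phi_1(0)$.

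Finally, by (4.8), the absolute values of the monomials of $\Theta$ at $t_0=A^{-3}$ sum to at most
$$C\gamma(P)\sum_\ell\frac{2^\ell(1+Nt_0^2)^\ell}{\ell!}\,t_0^{-2\ell}(At_0)^{3\ell}\le C\gamma(P).$$
As $t_n=\theta t_0$, the monomials of degree above $k$ contribute at most $C\gamma(P)\theta^{k+1}$ at $t_n$. ∎

We have $\theta^{\Lambda+1}\ge e^{-\Lambda^2}$ and $\gamma(P)\ge e^{-D}$. The two claims therefore show that every cell satisfies
$$|\mathbb EF_P(S_n)-\Psi_k(F_P)|\le C\theta^{k+1}\gamma(P)\qquad(0\le k\le\Lambda).\tag{4.9}$$

### 4.2 Proof of Proposition 4.1

We first bound the density of $\Psi_k$ crudely. By (i), the absolute values of the coefficients of $\chi_\ell$ sum to at most $(C\ell^2de^\Lambda)^\ell\le e^{3\Lambda\ell}$ for $\ell\le\Lambda+2$. For $j\le\Lambda$, the polynomial $\pi_j$ thus has coefficient sum at most $2^je^{9\Lambda j}$, and its degree is at most $3j$. A Hermite polynomial of degree $\ell$ has $L^2(\gamma)$-norm at most $\sqrt{\ell!}$. Hence
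$$\|d\Psi_k/d\gamma\|_{L^2(\gamma)}\le e^{10\Lambda^2}\qquad(k\le\Lambda).$$

For $K\in\mathcal P$, Proposition 2.3 gives $\|1_K-f_K\|_{L^2(\gamma)}\le3\sqrt\eta$. Therefore
$$|\Psi_k(K)-\Psi_k(f_K)|\le e^{-3\Lambda^2}.\tag{4.10}$$
Summing (4.9) over $\mathcal C$ and taking expectations gives
$$|\mathbb Ef_K(S_n)-\Psi_k(f_K)|\le C\theta^{k+1}\gamma(K).\tag{4.11}$$
Since $f_K\le1_K+\eta$ at every point, it follows that
$$\mathbb P(S_n\in K)\ge\Psi_\Lambda(K)-C\theta^{\Lambda+1}\gamma(K)-2e^{-3\Lambda^2}.\tag{4.12}$$

Let $K=\{s_j>0\text{ for all }j\}$ be the interior of the set corresponding to $R$. The polytopes
$$K_j=\{s_1>0,\dots,s_{j-1}>0,\ s_j<0\}$$
belong to $\mathcal P$, are disjoint, and lie outside that set. Together with $K$, they cover $\mathbb R^d$ up to a null set. The measure $\Psi_\Lambda$ is absolutely continuous and has total mass one. Applying (4.12) to $K$ and to all the $K_j$ gives
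$$|\mathbb P(S_n\in R)-\Psi_\Lambda(R)|\le C\theta^{\Lambda+1}.$$

Applying (4.10) and (4.11) with $k=r$ and with $k=\Lambda$ gives
$$|\Psi_\Lambda(R)-\Psi_r(R)|\le C\theta^{r+1}\gamma(K)+2e^{-3\Lambda^2}.$$
The total error is thus at most $C\theta^{r+1}(\gamma(K)+\theta^{\Lambda-r})$. The proposition follows, because $\theta^{\Lambda-r}\le\Lambda^{-\Lambda/2}\le e^{-\Lambda}$ and $C\theta\le(\Lambda^{700}/n)^{1/2}$. ∎

### 4.3 Proofs of results in Section 3

*Proof of Theorem 3.1.* Apply Proposition 4.1 with $\Lambda=\lfloor C_0L\rfloor$ and $C_0$ large. ∎

*Proof of Theorem 3.3.* We use the following bound from [1]; see [11, Lemma 2.2]. For the standard Gaussian density $\phi$ on $\mathbb R^p$, $p\ge3$, and every rectangle $R$,
$$\sum_{j_1,\dots,j_\ell}\Big|\int_R\partial_{j_1}\cdots\partial_{j_\ell}\phi\Big|\le C_\ell(\log p)^{\ell/2}.$$
Write $Z$ as $\sigma G$ plus an independent Gaussian vector, and condition on the latter. This gives
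$$|\Psi_k(R)-\Psi_{k-1}(R)|\le C(k,B/\sigma)(\log^3p/n)^{k/2}.\tag{4.13}$$

If $u$ has $s$ nonzero entries, then $\|u\cdot X\|_{\psi_1}\le(B/\sigma)\sqrt s\,\|u\|_\Sigma$. So once $n$ exceeds a threshold depending on $(r,B/\sigma,\kappa)$, Proposition 4.1 applies at order $2r+1$ with $\Lambda=\lfloor n^{1/(2\nu)}\rfloor$. Its error is at most $2n^{-(r+1)/2}$. Now use (4.13) to discard the terms of orders $r+1,\dots,2r+1$. For $n$ below the threshold, (4.13) alone proves the theorem after enlarging the constant. ∎

*Proof of Theorem 3.4.* Let $\Lambda=\lfloor C_0L\rfloor$, and let $\hat\Sigma$ be the sample covariance. We verify (i)–(iii) for the centered empirical law. Condition (i) always holds, because $|u\cdot(X_i-\bar X)|\le\sqrt n\,\|u\|_{\hat\Sigma}$.

There are at most $e^{\Lambda^7}$ sparse supports. For each, choose a $\Sigma$-orthonormal basis of the vectors with that support, modulo the kernel of $\Sigma$. Apply Condition 3.1(A), the Marcinkiewicz–Zygmund inequality and Markov's inequality with moments of order $3\Lambda^7$. With probability at least $1-e^{-\Lambda^7}$, the following hold in all these bases:

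- every coordinate of every $X_i$ is at most $C\Lambda^8$ in absolute value;
- all empirical first and second moments are within $\Lambda^{-7}$ of their expectations.

On this event, every sparse $u$ satisfies
$$\tfrac12\|u\|_\Sigma\le\|u\|_{\hat\Sigma}\le2\|u\|_\Sigma,\qquad\max_i|u\cdot X_i|\le C\Lambda^{11}\|u\|_\Sigma.$$
This proves (ii).

For (iii), it suffices to consider sparse $u$ with $1/2\le\|u\|_\Sigma\le2e^{\Lambda^9}$. The argument for (4.1) gives
$$|\mathbb Ee^{\mathrm iu\cdot X}|\le1-\kappa/32\le1-2/\Lambda.$$
On each support and on the event above, the true and empirical characteristic functions are $\Lambda^{12}$-Lipschitz for $\|\cdot\|_\Sigma$. Choose a deterministic $\Lambda^{-14}$-net with at most $e^{2\Lambda^{15}}$ points per support. By Hoeffding's inequality, the two functions differ by more than $1/(2\Lambda)$ at a given point with probability at most $4e^{-n/(16\Lambda^2)}$.

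A union bound now gives (iii), since centering does not change the modulus of a characteristic function. The total failure probability is at most $e^{-\Lambda}\le1/(pn)$. Apply Proposition 4.1 conditionally on the sample. ∎

## 5 Conclusion

Under Cramér's condition and sub-exponential tails, Edgeworth expansions over rectangles hold to every order, for every covariance matrix, in dimension up to $\exp(n^c)$ for a universal $c>0$. The same is true for Efron's bootstrap.

The exponent $\nu=700$ reflects crude estimates, so the bounds describe rates and are not numerically useful. We do not know whether the expansions hold throughout the range $\log^3p=o(n)$ suggested by Theorem 3.3. Coverage expansions for bootstrap confidence regions also remain to be developed, since they require the joint law of the statistic and its estimated quantile.

## Appendix: Proof of Lemma 2.2

Let $\xi\sim N(z,\lambda^2I)$ and $\sigma_j=s_j(\mu)>0$.

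(a) By Jensen's inequality, $e^{w\cdot(\mu-z)}\le e^De^{\lambda^2|w|^2/2}$ for every $w$. Take $w=(\mu-z)/\lambda^2$.

(b) Markov's inequality conditional on $P$ gives
$$e^{-D}/2\le\mathbb P(0<s_j(\xi)\le2\sigma_j)\le\sigma_j/(\lambda|a_j|).$$

(c) Start with $W=\{0\}$. While some $j$ violates the asserted inequality, add $a_j$ to $W$. Suppose that $k\ge1$ indices $j_1,\dots,j_k$ are chosen. Each coordinate of the Gaussian vector $(s_{j_i}(\xi)/\sigma_{j_i})_{i\le k}$ has conditional standard deviation above $15$, given the preceding coordinates. The density of this vector is therefore at most $(15\sqrt{2\pi})^{-k}$.

Given $\xi\in P$, Markov's inequality places the vector in $\{x\ge0:\sum_ix_i\le2k\}$ with probability at least $1/2$. This simplex has volume $(2k)^k/k!\le(2e)^k$. Hence
$$\frac{e^{-D}}2\le\Big(\frac{2e}{15\sqrt{2\pi}}\Big)^k\le\frac{e^{-k}}2,$$
and so $k\le D$. ∎
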